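\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vp}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nl}{\langle\hskip-2pt\langle}
\newcommand{\nr}{\rangle\hskip-2pt\rangle}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{Def}{Definition}

\begin{document}

\title[The subspaces of $S$ which are isomorphic to $S$]{The Banach space $S$ is isomorphic to all of its subspaces with an unconditional basis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46B03, 46B20, 46B28, 46B42}
\maketitle

\noindent
{\bf Abstract} We show that an infinite dimensional subspace of Schlumprecht's space $S$ is isomorphic to $S$ if and only if it has the approximation property and local unconditional structure. In particular, every unconditional basic sequence in $S$ spans a space isomorphic to $S$. The main step is to construct uniformly complemented copies in $S$ of all finite dimensional Banach lattices. We also show that neither hypothesis can be omitted, and that the result fails for quotients.

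\section{Introduction}

Schlumprecht \cite{S} constructed the space $S$ as the first arbitrarily distortable Banach space. In this paper we determine which subspaces of $S$ are isomorphic to $S$. Section 2 contains the finite dimensional part of the argument. In Section 3 we prove the main result: {\em an infinite dimensional closed subspace of $S$ is isomorphic to $S$ if and only if it has the approximation property and local unconditional structure}. In Section 4 we show that this is sharp. In particular we construct a subspace of $S$ which has local unconditional structure and fails the approximation property.

We begin with the earlier work. Androulakis and Schlumprecht \cite{AS} proved that $S$ is {\em complementably minimal}: each infinite dimensional subspace contains a copy of $S$ which is complemented in $S$. They also proved that $S$ is {\em subsequentially prime}: a basic sequence with complemented span has a subsequence whose span is isomorphic to $S$. They asked whether $S$ is {\em prime}, that is, isomorphic to all of its infinite dimensional complemented subspaces, and left this open even for complemented block subspaces. Kutzarova and Lin \cite{KL} showed that $S$ is isomorphic to every sum $(\sum_k\ell_\infty^{n_k})_S$.

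Our theorem needs no projection, no passage to a subsequence, and no relation between the subspace and the basis of $S$. As special cases, $S$ is prime and is isomorphic to all of its block subspaces (for the latter property see \cite[Question 2.7]{F} and \cite[Problem 6]{DLT}). Some hypothesis on the subspace is unavoidable, since by the work of Gowers \cite{G} and of Komorowski and Tomczak-Jaegermann \cite{KT} only $\ell_2$ is isomorphic to all of its infinite dimensional subspaces. A related phenomenon was found by Casazza and Kalton \cite[Section 4]{CK}: in certain Orlicz sequence spaces every unconditional basic sequence spans a space isomorphic to a complemented subspace.

We use local unconditional structure in the sense of Gordon and Lewis \cite{GL}.

\begin{Def}
A Banach space $Y$ has {\em local unconditional structure (l.u.st.)} if there is a $\lambda$ such that the inclusion into $Y$ of each finite dimensional subspace factors through a finite dimensional space with a $1$-unconditional basis, the product of the norms of the two factors being at most $\lambda$.
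\end{Def}

By \cite{FJT} (see also \cite[Chapter 17]{DJT}) this holds if and only if $Y^{**}$ is isomorphic to a complemented subspace of a Banach lattice. We write AP for the approximation property.

We now fix notation. Scalars are real, and $X\approx Y$ means that $X$ and $Y$ are isomorphic. The unit vector basis of $c_{00}$ is $(e_i)$, and $Ex$ is the restriction of $x$ to $E\subset\N$. We write $E<F$ if every element of $E$ is smaller than every element of $F$, and $x<y$ if $\supp x<\supp y$. Put $f(t)=\log_2(1+t)$. Then $S$ is the completion of $c_{00}$ under the norm satisfying
\begin{equation}\label{E:norm}
\|x\|=\|x\|_{\ell_\infty}\vee\sup_{\ell\ge2}\frac{p_\ell(x)}{f(\ell)},
\quad\text{where}\quad
p_m(x)=\sup_{E_1<\dots<E_m}\sum_{j=1}^m\|E_jx\|.
\end{equation}
The $E_j$ may be taken to be intervals which partition $\N$, and for $x\in c_{00}$ the suprema are attained. We have $p_1=\|\cdot\|$ and $p_m(x)\le\|x\|_{\ell_1}$, with equality if $m\ge\#\supp x$. Grouping the sets gives
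\begin{equation}\label{E:p}
p_m\le p_{m+1}\qquad\text{and}\qquad p_{km}\le f(k)p_m\le kp_m .
\end{equation}
By \cite{S}, the space $S$ is reflexive, $(e_i)$ is $1$-unconditional and $1$-subsymmetric, $\|\sum_{i\le k}e_i\|=k/f(k)$, and $f(st)\le f(s)f(t)$ for $s,t\ge1$. Put
$$v_k=\frac{f(k)}k\sum_{i\le k}e_i,\qquad v_k^*=\frac1{f(k)}\sum_{i\le k}e_i^* .$$
Then $\|v_k\|=\|v_k^*\|=v_k^*(v_k)=1$. Treating the pieces of size at least $\sqrt k$ separately from the others, we get $p_m(v_k)\le2+mf(k)/\sqrt k$. Thus, for each $m$,
\begin{equation}\label{E:v}
p_m(v_k)\le3\quad\text{for all large }k.
\end{equation}

Let $h\ge0$ be a function on intervals such that $\sum_{j\le k}h(E_j)\le f(k)h(E)$ whenever $k\ge1$ and $E_1<\dots<E_k$ are subintervals of $E$. Then \eqref{E:norm} and induction on $k$ give, for all such intervals,
\begin{equation}\label{E:h}
\Big\|\sum_{j\le k}h(E_j)e_j\Big\|\le h(E).
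\end{equation}
In particular $\|\sum\|x_n\|e_n\|\le\|\sum x_n\|$ if $x_1<x_2<\dots$.

We shall cut sums of blocks as follows. Let $x_i$ be supported by $H_i$, where $H_1<H_2<\dots$ are finite intervals, and put $x_I=\sum_{i\in I}x_i$ for an interval $I$. Let $E_1<\dots<E_\ell$ be intervals which partition $\N$. Put $I_j=\{i\in I:H_i\subset E_j\}$ and $D=I\setminus\bigcup_jI_j$. For $i\in D$ let $k_i+1\ge2$ be the number of $E_j$ which meet $H_i$. Then
\begin{equation}\label{E:cut}
\sum_{j\le\ell}\|E_jx_I\|\le\sum_{j\le\ell}\|x_{I_j}\|+\sum_{i\in D}p_{k_i+1}(x_i),
\qquad \#D\le\sum_{i\in D}k_i<\ell .
\end{equation}

Besides complementable minimality \cite[Theorem 2.1]{AS}, we use two published results about $S$. The first is \cite[Lemma 3.3]{AS}: the norm defined implicitly by
$$\nl x\nr=\|x\|_{\ell_\infty}\vee\sup_{\ell\ge3,\ E_1<\dots<E_\ell}\frac1{f(\ell/2)}\sum_{j\le\ell}\nl E_jx\nr$$
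is equivalent to $\|\cdot\|$. This norm is $1$-unconditional and $1$-subsymmetric, and for an absolute constant $C_0$ we have
\begin{equation}\label{E:double}
\|x\|\le\nl x\nr\le C_0\|x\|,\qquad
\sum_{j\le2\ell}\nl E_jx\nr\le f(\ell)\nl x\nr
\end{equation}
whenever $\ell\ge2$ and $E_1<\dots<E_{2\ell}$. The second is the theorem of \cite{KL} quoted above. Here $(\sum X_k)_S$ is normed by $\|\sum\|x_k\|e_k\|$. We need only its consequence that {\em every $S$-sum of finite dimensional spaces embeds into $S$}.

\section{Finite dimensional lattices are uniformly complemented in $S$}

A {\em lattice norm} on $\R^d$ is a norm which is invariant under changes of signs of the coordinates. In this section $C$ denotes an absolute constant whose value may change from line to line. We prove that the relations \eqref{E:p} are the only restrictions on a finite family of lattice norms which is to be induced by the $p_m$ on a complemented subspace.

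\begin{Thm}\label{T:local}
Let $(q_m)_{m\in\N}$ be lattice norms on $\R^d$ with $q_m\le q_{m+1}$ and $q_{km}\le f(k)q_m$ for all $k,m$. For every $M$ there are a finite interval $G$ and linear maps $J:\R^d\to G(S)$ and $Q:S\to\R^d$ such that $Q=QG$, $QJ$ is the identity, and
$$p_m(Ju)\le Cq_m(u),\qquad q_m(Qz)\le Cp_m(z)\qquad(m\le M,\ u\in\R^d,\ z\in S).$$
\end{Thm}

Taking all $q_m$ equal gives the statement in the title of the section. For a lattice norm $\rho$ on $\R^N$ put
$$\hat\rho(a)=\max\Big\|\sum_j\rho(E_ja)e_j\Big\|,\qquad
\hat\rho_m(a)=\max\sum_{j\le m}\hat\rho(E_ja),$$
both maxima being taken over successive intervals $E_j$.

\begin{Def}
The norm $\rho$ is {\em $K$-representable} if for every $M$ there are finite intervals $H_1<\dots<H_N$, and vectors $x_i$ and functionals $x_i^*$ supported by $H_i$, such that $x_i^*(x_i)=1$ and
\begin{align}
\rho\big((x_i^*(z))_{i\le N}\big)&\le K\|z\|&&(z\in S),\label{E:R1}\\
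p_m\Big(\sum a_ix_i\Big)&\le K\hat\rho_m(a)&&(a\in\R^N,\ m\le M).\label{E:R2}
\end{align}
\end{Def}

\begin{Thm}\label{T:rep}
Every lattice norm on $\R^N$ is $C$-representable.
\end{Thm}

We first deduce Theorem \ref{T:local} from this. Call $\psi:[0,\infty)\to[0,\infty)$ a {\em gauge} if it is concave and nondecreasing and $\psi(ks)\le f(k)\psi(s)$ for $k\in\N$ and $s\ge1$. Then $\psi(s)/s$ is nonincreasing. The function $f$ is a gauge, and so are positive linear combinations of gauges.

\begin{Lem}\label{L:gauge}
Let $\psi$ be a gauge and $a\in\R^N$. Suppose that $\rho(Ea)\le\delta\psi(1/\delta)$ for every nonempty interval $E\subset\{1,\dots,N\}$, where $\delta=\#E/N$. Then $\hat\rho_m(a)\le\psi(m)$ for all $m$.
\end{Lem}

\begin{proof}
If $\delta_j>0$ and $\delta_1+\dots+\delta_k\le\delta\le1$, concavity gives
$$\sum_j\delta_j\psi(1/\delta_j)\le\delta\psi(k/\delta)\le f(k)\delta\psi(1/\delta).$$
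So \eqref{E:h} applies to $h(E)=\delta\psi(1/\delta)$, and $\hat\rho(Ea)\le h(E)$. Now use the first of these inequalities with $\delta=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
For $s\ge0$ let $\tilde q_s(u)$ be the supremum of $\sum_{n\ge0}\lambda_nq_{n+1}(u)$ over the finitely supported probability vectors $(\lambda_n)$ with $\sum n\lambda_n\le s$. This is concave and nondecreasing in $s$. It is a gauge, because $q_{n+1}\le f(k)q_{\lfloor n/k\rfloor+1}$. Since $q_{n+1}\le(1+n/m)q_m$, we also have $q_m\le\tilde q_m\le2q_m$.

Choose $\vp>0$, and then a multiple $n$ of $M!$, such that
$$\vp f(M)\|u\|_{\ell_1}\le q_1(u)\quad\text{and}\quad d\,q_M(u)\le\vp f(n)\|u\|_{\ell_1}\qquad(u\in\R^d).$$
The gauge $\psi_u(s)=\tilde q_s(u)+\vp f(s)\|u\|_{\ell_1}$ satisfies $q_m(u)\le\psi_u(m)\le3q_m(u)$ for $m\le M$.

Write $a\in\R^{nd}$ as $(a^1,\dots,a^n)$ with $a^k\in\R^d$. For $m\le M$ let $\mathcal I_m$ be the partition of $\{1,\dots,n\}$ into $m$ equal intervals. Put
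$$\rho(a)=\max_{m\le M}\ \max_{I\in\mathcal I_m}q_m\Big(\sum_{k\in I}|a^k|\Big),\qquad a(u)=(u/n,\dots,u/n).$$
Let $E$ be a nonempty interval and $\delta=\#E/(nd)$. If $\#E\le d$, then $n\le1/\delta\le nd$, so
$$\rho(Ea(u))\le q_M(u)/n\le\delta\psi_u(1/\delta).$$
If $\#E>d$, then $E$ contains at most $2\delta n$ points of each residue class modulo $d$, so
$$\rho(Ea(u))\le\max_{m\le M}\min(1/m,2\delta)\,\psi_u(m)\le2\delta\psi_u(1/\delta).$$
By Lemma \ref{L:gauge}, $\hat\rho_m(a(u))\le6q_m(u)$ for $m\le M$.

Apply Theorem \ref{T:rep} to $\rho$ and $M$, and let $G$ contain all the $H_i$. Put $Ju=\sum_ia(u)_ix_i$ and $Qz=\sum_kb^k$, where $b=(x_i^*(z))_i$. Then $QJu=u$, and \eqref{E:R2} gives the estimate for $J$. For $I\in\mathcal I_m$ let $H_I$ be the union of the $H_i$ belonging to the copies of $\R^d$ with index in $I$. These $m$ sets are successive, so \eqref{E:R1} gives
$$q_m(Qz)\le\sum_{I\in\mathcal I_m}q_m\Big(\sum_{k\in I}|b^k|\Big)\le C\sum_{I\in\mathcal I_m}\|H_Iz\|\le Cp_m(z).$$
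This proves the theorem.
\end{proof}

Theorem \ref{T:rep} is proved in three stages. We represent $\ell_\infty$-sums of $\ell_1$-spaces, with the coordinates in any order. From these we build single vectors on which the $p_m$ take prescribed values. These vectors are then the blocks for a general $\rho$. The following criterion is used in the first and last stages.

\begin{Lem}\label{L:crit}
Let $\rho(e_i)=1$ for all $i$, and let $x_1<\dots<x_N$. Suppose that $p_M(x_i)\le K$ for all $i$, and that
\begin{equation}\label{E:large}
\sum_i|a_i|p_m(x_i)\le Kf(m)\rho(a)\qquad(a\in\R^N,\ m>M).
\end{equation}
Then \eqref{E:R2} holds with the constant $(C_0+1)K$.
\end{Lem}

\begin{proof}
We may take $K=1$. Fix $a$. For an interval $I$ put $y_I=\sum_{i\in I}a_ix_i$, and let $\nu(I)$ be the maximum of $\nl\sum_j\rho(F_ja)e_j\nr$ over successive subintervals $F_j$ of $I$. By \eqref{E:double} we have $\rho(Ia)\le\nu(I)\le C_0\hat\rho(Ia)$. Moreover, for $\ell\ge2$ the sum of $\nu$ over at most $2\ell$ successive subintervals of $I$ is at most $f(\ell)\nu(I)$.

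We show by induction on $\#I$ that $\|y_I\|\le\nu(I)$. This is clear if $\|y_I\|=\|y_I\|_{\ell_\infty}$. Otherwise $f(\ell)\|y_I\|=p_\ell(y_I)$ for some $\ell\ge2$. If $\ell>M$, use \eqref{E:large}. If $\ell\le M$, apply \eqref{E:cut} to a partition which attains $p_\ell(y_I)$. No $I_j$ equals $I$, because $f(\ell)>1$. Hence
$$p_\ell(y_I)\le\sum_j\nu(I_j)+\sum_{i\in D}\nu(\{i\})\le f(\ell)\nu(I).$$
Finally, for $m\le M$, another use of \eqref{E:cut} bounds $p_m(\sum a_ix_i)$ by $C_0\sum_{j\le m}\hat\rho(I_ja)+\sum_{i\in D}|a_i|$, which is at most $(C_0+1)\hat\rho_m(a)$.
\end{proof}

The use of flat vectors of very different lengths to produce $\ell_\infty$-sums in $S$ is known from \cite{KL}. We need the following form of it.

\begin{Lem}\label{L:color}
For every coloring $\kappa:\{1,\dots,N\}\to\{1,\dots,r\}$ the norm $\rho(a)=\max_c\sum_{\kappa(i)=c}|a_i|$ is $C$-representable.
\end{Lem}

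\begin{proof}
We may assume $f(M)\ge N$. By \eqref{E:v} we can choose $M=M_1<k_1<M_2<\dots<M_r<k_r$ with $p_{M_c}(v_{k_c})\le3$ and $f(M_{c+1})\ge Nf(k_c)$. Let $x_i$ and $x_i^*$ be successive translates of $v_k$ and $v_k^*$, where $k=k_{\kappa(i)}$. Since $k_c\ge N$,
$$\sum_{\kappa(i)=c}|x_i^*(z)|\le\frac{f(Nk_c)}{f(k_c)}\|z\|\le2\|z\|.$$
Let $m>M$, and let $c$ be largest with $M_c\le m$. If $\kappa(i)<c$, then $p_m(x_i)\le\|x_i\|_{\ell_1}\le f(m)/N$. If $\kappa(i)=c$, then $p_m(x_i)\le f(m)$. If $\kappa(i)>c$, then $p_m(x_i)\le3\le3f(m)/N$. So Lemma \ref{L:crit} applies with $K=4$.
\end{proof}

\begin{Lem}\label{L:one}
Let $\psi$ be a gauge with $\psi(1)>0$, and let $M\in\N$. There are finitely supported $x$ and $x^*$ with $x^*(x)=1$ and
$$p_m(x)\le C\psi(m),\qquad\psi(m)|x^*(z)|\le Cp_m(z)\qquad(m\le M,\ z\in S).$$
\end{Lem}

\begin{proof}
We may assume $\psi(1)=1$ and $M=2^T$. Put $d(t)=\lfloor\log_2\psi(2^t)\rfloor$. Then $d(0)=0$ and $d(t)-d(t-1)\in\{0,1\}$. Identify $\{1,\dots,2^T\}$ with $\{0,1\}^T$, ordered lexicographically. Color each point by the list of its digits in those positions $t$ for which $d(t)>d(t-1)$, and let $\rho$ be the corresponding norm of Lemma \ref{L:color}.

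Fixing the first $t$ digits defines a dyadic interval of level $t$. It contains $2^{d(T)-d(t)}$ colors, each equally often. Let $a=2^{d(T)-T}(1,\dots,1)$. For such an interval $E$ we get $\rho(Ea)=2^{d(t)-t}$. An arbitrary interval $E$ with $2^{-t-1}<\delta=\#E/2^T\le2^{-t}$ is covered by two dyadic intervals of level $t$. Hence $\rho(Ea)\le2\cdot2^{-t}\psi(2^t)\le4\delta\psi(1/\delta)$, and Lemma \ref{L:gauge} gives $\hat\rho_m(a)\le4\psi(m)$.

Take $H_i,x_i,x_i^*$ from Lemma \ref{L:color}, and put $x=\sum a_ix_i$ and $x^*=2^{-d(T)}\sum x_i^*$. Then $x^*(x)=1$, and $p_m(x)\le C\psi(m)$ for $m\le M$. If $E$ is dyadic of level $t$ and $H_E=\bigcup_{i\in E}H_i$, then \eqref{E:R1} gives
$$\sum_{i\in E}|x_i^*(z)|\le C2^{d(T)-d(t)}\|H_Ez\|.$$
Summing over $E$ we obtain $2^{d(t)}|x^*(z)|\le Cp_{2^t}(z)$. It remains to note that $\psi(m)\le4\cdot2^{d(t)}$ for $2^t\le m<2^{t+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rep}]
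Rescaling the coordinates and enlarging $M$, we assume $\rho(e_i)=1$ and $M\ge4^N$. Choose $g_1,\dots,g_r\in[0,1]^N$ with
$$\tfrac12\rho(a)\le\max_j\sum_ig_j(i)|a_i|\le\rho(a).$$
Each $g_j$ will be given its own range of values of $m$. Let $A_1=M$ and $A_{j+1}=A_j^2$, and put
$$\theta_j(s)=f(s/A_j)-f(s/A_{j+1}),\qquad\psi_i=2+\sum_{j\le r}g_j(i)\theta_j .$$
Each $\theta_j$ vanishes at $0$ and has a positive decreasing derivative. By telescoping, $\sum_j\theta_j(s)\le f(s/M)$ and $\sum_j(\theta_j(ks)-\theta_j(s))\le\log_2k$. Since $2\sqrt k\le k+1$, it follows that
$$\psi_i(ks)\le\psi_i(s)+\log_2k\le(1+\tfrac12\log_2k)\psi_i(s)\le f(k)\psi_i(s).$$
Thus $\psi_i$ is a gauge. Also $\psi_i(M)\le3$, and
\begin{equation}\label{E:psi}
\sum_i|a_i|\psi_i(m)\le(2N+f(m))\rho(a)\le3f(m)\rho(a)\qquad(m\ge M).
\end{equation}

We choose integers $A_{r+1}\le M_1<\dots<M_N$ and pairs $(x_i,x_i^*)$ inductively. First take $M_i$ with $f(M_i)\ge N\|x_{i'}\|_{\ell_1}$ for all $i'<i$. Then take $(x_i,x_i^*)$ from Lemma \ref{L:one} for $\psi_i$ and $M_i$, translated into an interval $H_i>H_{i-1}$.

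We have $p_M(x_i)\le C$. Let $m>M$, and let $i_0$ be the number of $i$ with $M_i<m$. Then $p_m(x_i)$ is at most $f(m)/N$ if $i<i_0$, at most $f(m)\|x_i\|\le Cf(m)$ if $i=i_0$, and at most $C\psi_i(m)$ if $i>i_0$. With \eqref{E:psi} this gives \eqref{E:large}, and Lemma \ref{L:crit} gives \eqref{E:R2}.

To prove \eqref{E:R1}, fix $j$ and let $m=A_{j+1}$. Then $\theta_j(m)=f(A_j)-1\ge f(A_j)/2$ and $f(Nm)\le3f(A_j)$. Therefore
\begin{align*}
\frac{f(A_j)}2\sum_ig_j(i)|x_i^*(z)|&\le\sum_i\psi_i(m)|x_i^*(z)|\le C\sum_ip_m(H_iz)\\
&\le Cf(Nm)\|z\|\le3Cf(A_j)\|z\|.
\end{align*}
Taking the maximum over $j$ finishes the proof.
\end{proof}

\section{Subspaces with the AP and l.u.st. are isomorphic to $S$}

We can now state the main theorem in full.

\begin{Thm}\label{T:main}
For an infinite dimensional closed subspace $Y$ of $S$ the following are equivalent.
\begin{enumerate}
\item $Y$ is isomorphic to $S$.
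\item $Y$ has an unconditional basis.
\item $Y$ is isomorphic to a complemented subspace of a space with an unconditional basis.
\item $Y$ has the AP and l.u.st.
\end{enumerate}
\end{Thm}

We shall obtain it by applying the next theorem twice, once to $Y$ and once to an auxiliary space.

\begin{Thm}\label{T:factor}
Every closed subspace of $S$ with the AP and l.u.st. is isomorphic to a complemented subspace of $S$.
\end{Thm}

To assemble the maps of Theorem \ref{T:local} we need to know that finitely many values $p_m(x_n)$ for each $n$ control the norm of $\sum x_n$. The proof combines two devices from \cite{AS}: the norm $\nl\cdot\nr$, and the isolation of one exceptional block before which everything is negligible.

\begin{Prop}\label{P:comp}
Let $x_1,\dots,x_N$ be supported by finite intervals $G_1<\dots<G_N$, and let $M_n\in\N$ satisfy
\begin{equation}\label{E:growth}
f(M_n)\ge2^i\,\#G_i\qquad(i<n).
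\end{equation}
Let $\cK_1,\dots,\cK_N$ be nonempty finite subsets of $c_{00}$, supported by successive intervals. If $p_m(x_n)\le\max_{y\in\cK_n}p_m(y)$ for all $n$ and all $m\le M_n$, then
$$\Big\|\sum x_n\Big\|\le5C_0\max_{y_n\in\cK_n}\Big\|\sum y_n\Big\|.$$
\end{Prop}

If the assumed inequality holds for all $m$, condition \eqref{E:growth} is of course no restriction.

\begin{proof}
For an interval $I$ put
$$\nu(I)=\max_{y_n\in\cK_n}\nl\sum_{n\in I}y_n\nr,\qquad\omega(I)=\sum_{n\in I}2^{-n}\|x_n\|,$$
and let $\nu'(I)$ be the maximum of $\nu(I')+\nu(I'')$ over subintervals $I'<I''$ of $I$, possibly empty. Note that $\|x_n\|\le\nu(\{n\})$. Hence $\omega\le\nu\le\nu'\le2\nu$, and it suffices to prove
\begin{equation}\label{E:ind}
\|x_I\|\le2\nu(I)+\nu'(I)+\omega(I).
\end{equation}

We use induction on $\#I$. The case $\|x_I\|=\|x_I\|_{\ell_\infty}$ is clear. Otherwise $f(\ell)\|x_I\|=\sum_j\|E_jx_I\|$ for a partition into $\ell\ge2$ intervals. In the notation of \eqref{E:cut}, no $I_j$ equals $I$. Let $n_0$ be the largest $n\in D$ with $k_n>M_n$, or $n_0=0$ if there is none. A superscript $+$ will denote intersection with $(n_0,\infty)$. By \eqref{E:cut}, the induction hypothesis and $p_{k+1}\le2p_k$,
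$$\sum_j\|E_jx_{I^+}\|\le2\Big[\sum_j\nu(I_j^+)+\sum_{n\in D^+}\max_{y\in\cK_n}p_{k_n}(y)\Big]+\sum_j\nu'(I_j^+)+\omega(I^+).$$
Each $n\in I^+$ occurs in just one term of the bracket, so one choice of the $y_n$ attains all the maxima in it. The bracket is then at most a sum of $\nl\cdot\nr$-norms of fewer than $2\ell$ successive pieces of $\sum_{n\in I^+}y_n$. By \eqref{E:double} it is at most $f(\ell)\nu(I^+)$. For the same reason $\sum_j\nu'(I_j^+)\le f(\ell)\nu(I^+)$. Thus
$$\frac1{f(\ell)}\sum_j\|E_jx_{I^+}\|\le3\nu(I^+)+\omega(I^+).$$
If $n_0=0$ this proves \eqref{E:ind}. Otherwise $\ell>M_{n_0}$. By \eqref{E:growth}, each $x_n$ with $n<n_0$ contributes at most $\|x_n\|_{\ell_1}/f(\ell)\le2^{-n}\|x_n\|$ to $\|x_I\|$. The block $x_{n_0}$ contributes at most $\|x_{n_0}\|\le\nu(\{n_0\})$. Since $\nu(\{n_0\})+\nu(I^+)\le\nu'(I)$, we again get \eqref{E:ind}.
\end{proof}

The next lemma is a standard convexity argument (cf. \cite{K}).

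\begin{Lem}\label{L:convex}
Let $Y$ be a closed subspace of $S$, let $T_k:Y\to S$ be finite rank operators tending pointwise to $0$, and let $\vp_j>0$. There are integers $0=n_0<n_1<\dots$ and weights $\lambda_k\ge0$ such that, for all $j\ge1$,
$$\sum_{n_{j-1}<k\le n_j}\lambda_k=1\qquad\text{and}\qquad\Big\|\sum_{n_{j-1}<k\le n_j}\lambda_kT_k\Big\|\le\vp_j.$$
\end{Lem}

\begin{proof}
The functions $(y,z^*)\mapsto z^*(T_ky)$ are continuous on the product of the weakly compact unit balls of $Y$ and $S^*$. They are uniformly bounded and tend to $0$ pointwise, hence weakly. Apply Mazur's theorem to the tails of this sequence.
\end{proof}

Let $\pi_k$ be the basis projections of $S$. Given weights as in the lemma, put
\begin{equation}\label{E:D}
D_j=\sum_{n_{j-1}<k\le n_j}\lambda_k\pi_k,\qquad\Delta_j=D_j-D_{j-1},\qquad\tilde\Delta_j=D_{j+1}-D_{j-2},
\end{equation}
with $D_j=0$ and $n_j=0$ for $j\le0$. These are multiplications by sequences with values in $[0,1]$. The sequence $\Delta_j$ is supported by $(n_{j-2},n_j]$, and $\tilde\Delta_j$ by $(n_{j-3},n_{j+1}]$. Moreover $\tilde\Delta_j\Delta_j=\Delta_j$ and $\sum_j\Delta_jz=z$.

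\begin{proof}[Proof of Theorem \ref{T:factor}]
Let $Y$ be the subspace and put $\eta_j=4^{-j}/2$. Since $Y$ is separable and reflexive and has the AP, Grothendieck's theorem \cite[Section 1.e]{LT1} gives a sequence of finite rank operators $T_k$ on $Y$ tending pointwise to the identity. Apply Lemma \ref{L:convex} to $T_k-\pi_k|_Y$, with small enough $\vp_j$. Replacing $\pi_k$ by $T_k$ in \eqref{E:D}, we get finite rank operators $A_j,\tilde A_j:Y\to Y$ with
$$\|A_j-\Delta_j|_Y\|\le\eta_j,\qquad\|\tilde A_j-\tilde\Delta_j|_Y\|\le\eta_j.$$

By \cite{FJT} there are a Banach lattice $L$ and operators $\iota:Y\to L$ and $P:L\to Y$ with $P\iota=\mathrm{Id}$ and $\|P\|=1$. Put $\lambda=\|\iota\|$. Passing to $L^{**}$ we may assume that $L$ is order complete. By Freudenthal's spectral theorem, finitely many elements of $L$ can then be approximated from the span of finitely many disjoint positive elements. So there are finite dimensional sublattices $U_j\subset L$ and operators $B_j:Y\to U_j$ with $\|B_j-\iota A_j\|\le\eta_j$. Every finite sum $\sum\pm\Delta_j$ is a contraction, so every finite sum $\sum\pm B_j$ has norm at most $2\lambda$.

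For $u\in U_j$ put
\begin{gather*}
\cK_j(u)=\{\tilde\Delta_jPv:v\in U_j,\ |v|=|u|\}\cup\{2^{-j}\|u\|e_{n_{j+1}}\},\\
q_m^j(u)=\max_{y\in\cK_j(u)}p_m(y).
\end{gather*}
By \eqref{E:p}, the lattice norms $(q_m^j)_m$ on $U_j$ satisfy the hypothesis of Theorem \ref{T:local}. Inductively choose $M_j\ge n_{j+1}$ satisfying \eqref{E:growth}, and then $G_j,J_j,Q_j$ from that theorem for $M=M_j$, translated so that $G_1<G_2<\dots$. We claim that
$$Vy=\sum_jJ_jB_jy\qquad\text{and}\qquad Wz=\sum_j\tilde A_jPQ_jz$$
define bounded operators $V:Y\to S$ and $W:S\to Y$. In the estimates below, $j$ runs through a finite subset of one residue class modulo $4$, so that the $\tilde\Delta_j$ are supported by successive intervals. Such estimates suffice, since a block series with bounded partial sums converges in the reflexive space $S$.

Let $\|y\|\le1$ and $u_j=B_jy$. We have $p_m(J_ju_j)\le Cq_m^j(u_j)$ for $m\le M_j$. By Proposition \ref{P:comp} it is enough to bound $\|\sum y_j\|$ for $y_j\in\cK_j(u_j)$. The terms $2^{-j}\|u_j\|e_{n_{j+1}}$ contribute at most $2\lambda$. For the others we use Krivine's theorem \cite[Theorem 1.f.14]{LT2}: every operator $T$ between Banach lattices satisfies
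\begin{equation}\label{E:Kr}
\Big\|\Big(\sum|Tz_j|^2\Big)^{1/2}\Big\|\le K_G\|T\|\,\Big\|\Big(\sum|z_j|^2\Big)^{1/2}\Big\|.
\end{equation}
If $|u_j'|=|u_j|$, then disjointness, \eqref{E:Kr} and Khintchine's inequality give
\begin{align*}
\Big\|\sum\tilde\Delta_jPu_j'\Big\|&\le\Big\|\Big(\sum|Pu_j'|^2\Big)^{1/2}\Big\|\le K_G\Big\|\Big(\sum|u_j|^2\Big)^{1/2}\Big\|\\
&\le\sqrt2K_G\,\mathbb E\Big\|\sum\pm u_j\Big\|\le2\sqrt2K_G\lambda.
\end{align*}
So $V$ is bounded.

Let $z\in S$. For $m\le M_j$ we have
$$p_m(\tilde\Delta_jPQ_jz)\le q_m^j(Q_jz)\le Cp_m(G_jz).$$
The left side is constant for $m\ge n_{j+1}$, so the outer inequality holds for all $m$. Proposition \ref{P:comp} gives $\|\sum\tilde\Delta_jPQ_jz\|\le5C_0C\|z\|$. Also $\|Q_jz\|\le2^jq_1^j(Q_jz)\le2^jC\|z\|$, whence $\|(\tilde A_j-\tilde\Delta_j)PQ_jz\|\le2^{-j}C\|z\|$. So $W$ is bounded, and its values lie in $Y$.

Finally $WV=\sum_j\tilde A_jPB_j$. Since $\|PB_j-\Delta_j|_Y\|\le2\eta_j$, we have $\|PB_j\|\le2$ and
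$$\|\tilde A_jPB_j-\Delta_j|_Y\|\le\|(\tilde A_j-\tilde\Delta_j)PB_j\|+\|\tilde\Delta_j(PB_j-\Delta_j|_Y)\|\le4\eta_j.$$
Hence $\|WV-\mathrm{Id}\|\le2/3$. So $WV$ is invertible, $V$ is an embedding, and $V(WV)^{-1}W$ is a projection onto $V(Y)$.
\end{proof}

The next proposition replaces the infinite sum in Pe{\l}czy\'nski's decomposition method \cite{P1}. An absorbing space is also used in \cite{KL}, for $Y=(\sum\ell_\infty^{n_k})_S$. Here $Y$ is not assumed to have any decomposition.

\begin{Prop}\label{P:absorb}
If $Y$ is complemented in $S$, then $Y\oplus S\approx S$.
\end{Prop}

\begin{proof}
Let $P$ be a projection onto $Y$. Lemma \ref{L:convex}, applied on $S$ to $P\pi_k-\pi_kP$, gives $D_j$ as in \eqref{E:D} with $\|PD_j-D_jP\|\le4^{-j}$. For $j\ge0$ consider the multiplier
$$w_j=\sum_{k=0}^j2^{k-j}(1-D_k).$$
Then $\|Pw_j-w_jP\|\le2^{-j}$ and $w_j\ge1-D_j$. From $w_{j+1}=\frac12w_j+1-D_{j+1}$ we get $\frac12w_j\le w_{j+1}\le\frac32w_j$. For a finitely nonzero sequence $z=(z_j)_{j\ge0}$ in $S$ put
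$$\alpha(z)=\Big\|\Big(\sum_{j\ge0}|w_jz_j|^2\Big)^{1/2}\Big\|,\qquad\beta(z)=\Big\|\sum_{j\ge1}\|D_jz_j\|e_j\Big\|.$$
Let $X$ be the completion under $\alpha+\beta$. It has a $1$-unconditional basis, and $\sup_j\|z_j\|\le\alpha(z)+\beta(z)$.

We first show that $X$ embeds into $S$. Define $w_j'$ like $w_j$, but summing only over $j/2\le k\le j$, and define $\alpha'$ accordingly. We still have $\sup_j\|z_j\|\le\alpha'(z)+\beta(z)$, and $\sum_j\|w_j-w_j'\|<\infty$. So $\alpha'+\beta$ is an equivalent norm. At each coordinate only finitely many $w_j'$ are nonzero. Thus $\alpha'(z)$ is the norm of a linear image of $z$ in an $S$-sum of finite dimensional Euclidean spaces. Likewise $\beta(z)$ is the norm of $(D_jz_j)_j$ in an $S$-sum of finite dimensional spaces. Hence $X$ embeds into $S\oplus S\approx S$. By Theorem \ref{T:factor} it is isomorphic to a complemented subspace of $S$.

By \eqref{E:Kr} and the summability of the commutators, $\tilde Pz=(Pz_j)_j$ is a bounded projection on $X$. It commutes with the shift $\sigma z=(0,z_0,z_1,\dots)$. We have $\frac12\alpha(z)\le\alpha(\sigma z)\le\frac32\alpha(z)$ and
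$$\beta(z)\le\beta(\sigma z)\le\beta(z)+\Big\|\sum_{j\ge0}\|\Delta_{j+1}z_j\|e_{j+1}\Big\|\le\beta(z)+2\alpha(z).$$
For the last inequality, note that $\Delta_{j+1}\le w_j$ and that the vectors $\Delta_{j+1}z_j$ with $j$ of one parity are successive, and use \eqref{E:h}. So $\sigma$ is an isomorphism of $X$ onto $\{z:z_0=0\}$.

Consequently $Z=\tilde P(X)$ satisfies $Z\approx Y\oplus\sigma Z\approx Y\oplus Z$. Writing $S\approx Z\oplus Z'$, we obtain $Y\oplus S\approx Y\oplus Z\oplus Z'\approx S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Only $(4)\Rightarrow(1)$ needs proof. By Theorem \ref{T:factor} and Proposition \ref{P:absorb}, $Y\oplus S\approx S$. By complementable minimality, $Y\approx Y'\oplus S$ for some $Y'$. Therefore
$$Y\approx Y'\oplus S\approx Y'\oplus S\oplus S\approx Y\oplus S\approx S,$$
as required.
\end{proof}

\section{The characterization is sharp}

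\begin{Thm}\label{T:sharp}
The space $S$ has
\begin{enumerate}
\item[(a)] a subspace with the AP which fails l.u.st.;
\item[(b)] a subspace with l.u.st. which fails the AP;
\item[(c)] a quotient with an unconditional basis which does not embed into $S$.
\end{enumerate}
\end{Thm}

Part (a) is immediate. The l.u.st. constants of the spaces $\mathcal L(\ell_2^n)$ tend to infinity \cite{GL}, so their $S$-sum is an example. Part (b) rests on the following proposition.

\begin{Prop}\label{P:lattice}
There is a Banach lattice $L$ without the AP, and there are commuting compact contractions $R_\vp$ on $L$ which tend pointwise to the identity as $\vp\to0$.
\end{Prop}

We combine the trace argument of Szankowski \cite{Sz} with the idea of Willis \cite{W} of gaining compactness by integrating along a real parameter. The two are linked by convolutions with measures of very small support. An operator is called {\em approximable} if it is a norm limit of finite rank operators. Recall that every compact operator into a space with the AP is approximable.

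\begin{proof}
{\em Step 1: convolutions.} Let $\Omega=\{0,1\}^\N$, with addition modulo $2$ and Haar measure $\mu$. Let $U_n$ be the subgroup on which the first $n$ coordinates vanish, and call its cosets {\em $n$-atoms}. Group the coordinates so that $\Omega=\prod_k\Omega_k$ with $\Omega_k=\{0,1\}^{k^2}$.

Choose $8k^2$ points of $\Omega_k$ independently at random. By Hoeffding's inequality, the mean of a nontrivial character over these points exceeds $1/2$ in modulus with probability at most $2e^{-k^2}$. Since $2(2^{k^2}-1)e^{-k^2}<1$, there is a probability measure $\sigma_k$ on at most $8k^2$ points whose nontrivial Fourier coefficients have modulus at most $1/2$. Translating, we may assume $0\in\supp\sigma_k$.

For $0\le s\le t\le1$ let $T_{s,t}$ be convolution with
$$\nu_{s,t}=\bigotimes_k\sigma_k^{*(\lfloor kt\rfloor-\lfloor ks\rfloor)}.$$
Then $T_{s,t}T_{r,s}=T_{r,t}$. For $s<t$ the Fourier coefficients of $\nu_{s,t}$ tend to $0$, so $T_{s,t}$ is compact on $L_2(\mu)$. Put $\Gamma_t=\supp\nu_{t,1}$ and $\Gamma=\Gamma_0$. Then
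$$0\in\Gamma_t\subset\Gamma_t+\supp\nu_{s,t}=\Gamma_s.$$
Let $d_n$ be the number of $n$-atoms which meet $\Gamma$. If the $n$-th coordinate belongs to $\Omega_k$, then $d_n\le\prod_{i\le k}(8i^2)^i$ and $n\ge(k-1)^3/3$. Hence $d_n=2^{o(n)}$.

\smallskip
{\em Step 2: partitions.} Put $r_n=\lfloor2^{n/8}\rfloor$. For some $n_0$ there are partitions $\cP_n$, $n\ge n_0$, of $\Omega$ into $r_n$ unions of $n$-atoms such that
\begin{equation}\label{E:part}
\mu(A)\le\frac2{r_n},\qquad\mu((A+h)\cap B)\le\frac3{r_nr_m}\qquad(A\in\cP_n,\ B\in\cP_m).
\end{equation}
Here $h\in\Omega$ is arbitrary if $m\ne n$, and $h\notin U_n$ if $m=n$.

Indeed, given the earlier partitions, assign the $n$-atoms independently and uniformly to $r_n$ classes. By symmetry we need only consider $m\le n$. The two measures in \eqref{E:part} have expectations at most $1/r_n$ and $2/(r_nr_m)$. Each is a sum of at most $2^n$ independent variables with values in $[0,2^{1-n}]$; when $m=n$, group the atoms into the pairs $\{a,a+h\}$. By Hoeffding's inequality, each exceeds its expectation by $r_n^{-2}$ with probability at most $\exp(-2^{n/2-1})$. There are at most $n2^nr_n^2+r_n$ conditions, so for large $n$ they can all be met.

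\smallskip
{\em Step 3: a scale of lattices.} For $0\le t\le1$ let $X_t$ be the completion of the locally constant functions on $\Omega$ under
$$\|\phi\|_{X_t}=\sup\Big\{n^{-t}\Big(r_n\int_{A+\gamma}|\phi|^2d\mu\Big)^{1/2}:n\ge n_0,\ A\in\cP_n,\ \gamma\in\Gamma_t\Big\}.$$
This norm is nonincreasing in $t$ and lies between $\|\phi\|_{L_2}/n_0$ and $\sqrt2\|\phi\|_\infty$. Since $|T_{s,t}\phi|^2\le T_{s,t}|\phi|^2$, each term with index $n$ in $\|T_{s,t}\phi\|_{X_t}$ is at most $n^{s-t}\|\phi\|_{X_s}$. So $T_{s,t}:X_s\to X_t$ is a contraction, and for every $N$
$$\|T_{s,t}\phi\|_{X_t}\le r_N^{1/2}\|T_{s,t}\phi\|_{L_2}+N^{s-t}\|\phi\|_{X_s}.$$
It follows that $T_{s,t}:X_s\to X_t$ is compact when $s<t$.

\smallskip
{\em Step 4: $T_{0,1}$ is not approximable.} For an operator $T:X_0\to X_1$ put
$$\tau_n(T)=\sum_a\int_{a+\Gamma}T1_a\,d\mu,$$
where $a$ runs through the $n$-atoms. Then $\tau_n(T_{0,1})=1$. If $T=\xi\otimes\phi$ with $\xi\in X_0^*$ and $\phi$ locally constant, then $\sum_a|\xi(1_a)|\le\sqrt2\|\xi\|$, so
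$$|\tau_n(T)|\le\sqrt2\|\xi\|\,\|\phi\|_\infty d_n2^{-n}\to0.$$
It therefore suffices to show that the functionals $\tau_n$ converge in norm. We have
$$\tau_{n-1}(T)-\tau_n(T)=\sum_h\sum_a\int_aT1_{a+h}\,d\mu,$$
where $h$ runs through representatives of the at most $d_n$ cosets of $U_n$ in $(\Gamma+U_{n-1})\setminus(\Gamma+U_n)$. With independent random signs $\epsilon_a$, the inner sum equals
$$\sum_{A\in\cP_n}\mathbb E\int\Big(\sum_{a\subset A}\epsilon_a1_a\Big)\,T\Big(\sum_{a\subset A}\epsilon_a1_{a+h}\Big)d\mu.$$
For these $h$ and all $\gamma\in\Gamma$ we have $h+\gamma\notin U_n$. So \eqref{E:part} gives $\|1_{A+h}\|_{X_0}\le(3/r_n)^{1/2}$. By the Cauchy--Schwarz inequality, $\int_A|\phi|\,d\mu\le\sqrt2\,nr_n^{-1}\|\phi\|_{X_1}$. Thus $\|\tau_{n-1}-\tau_n\|\le\sqrt6\,nd_nr_n^{-1/2}$, which is summable.

\smallskip
{\em Step 5: the lattice $L$.} Consider step functions $F$ on $[0,1]$ whose values are locally constant functions on $\Omega$. Let $L$ be their completion under the lattice norm $\int_0^1\|F(t)\|_{X_t}dt$. Put
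$$(V_hF)(t)=T_{t-h,t}F(t-h)\ \text{ for }t\ge h,\qquad(V_hF)(t)=0\ \text{ for }t<h.$$
This is a semigroup of contractions. A step function $F$ involves only finitely many $\Omega_k$. So $V_hF$ is again a step function, is bounded by $\sup|F|$, and agrees with $F$ outside a set of $t$ of measure $O(h)$. Hence the semigroup is strongly continuous. The operators $R_\vp=\vp^{-1}\int_0^\vp V_h\,dh$ are commuting contractions which tend pointwise to the identity, and
$$(R_\vp F)(t)=\frac1\vp\int_{\max(0,t-\vp)}^tT_{s,t}F(s)\,ds.$$

For $I=[a,b]$ define contractions $\alpha_I:X_a\to L$ and $\beta_I:L\to X_b$ by
$$(\alpha_I\phi)(t)=1_I(t)T_{a,t}\phi,\qquad\beta_IF=\int_IT_{s,b}F(s)\,ds.$$
Divide $[0,1]$ into intervals of length $\eta$. Sum $\vp^{-1}\alpha_{I'}T_{b,a'}\beta_I$ over the pairs $I=[a,b]$, $I'=[a',b']$ of these intervals with $b<a'$ and $b'-a\le\vp$. The sum is compact by Step 3. The rectangles $I\times I'$ cover all $(s,t)$ with $2\eta<t-s<\vp-2\eta$, so the sum is within $4\eta/\vp$ of $R_\vp$. Thus $R_\vp$ is compact.

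Finally let $I=[\frac12,1]$. The operator $\alpha_IT_{0,1/2}:X_0\to L$ is compact. It is not approximable, because $\beta_I\alpha_IT_{0,1/2}=\frac12T_{0,1}$. So $L$ fails the AP.
\end{proof}

We turn the operators $R_\vp$ into a projection, in the spirit of \cite{P2}.

\begin{proof}[Proof of Theorem \ref{T:sharp}(b)]
Let $g(x)=3x^2-2x^3$. The operators $g(R_\vp)$ are uniformly bounded and tend pointwise to the identity. As $L$ fails the AP, one of them, say $g(K_1)$, is not approximable. By compactness we can choose $K_m=R_{\vp_m}$, $\vp_m\to0$, with $\|(\mathrm{Id}-K_m)K_n\|\le2^{-m}$ for $n<m$. Put $K_0=0$ and, for $n\ge1$,
$$a_n=K_n-K_{n-1},\qquad b_n=3(K_n+K_{n-1})-2(K_n^2+K_nK_{n-1}+K_{n-1}^2).$$
Then $b_na_n=g(K_n)-g(K_{n-1})$, so $\sum_nb_na_n=\mathrm{Id}$ pointwise.

Both $a_n$ and $b_n$ are fixed polynomials in $(K_n,K_{n-1})$ which vanish at $(0,0)$ and at $(1,1)$. So each is a combination of $K_n$ and $K_{n-1}$, and also a combination of $\mathrm{Id}-K_n$ and $\mathrm{Id}-K_{n-1}$, with uniformly bounded polynomial coefficients. Using the first form for the smaller index and the second for the larger, we obtain $\|a_mb_n\|\le C2^{-|m-n|}$.

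Summing along diagonals and using subsymmetry, we see that the matrix $(a_mb_n)$ defines a bounded operator $P$ on the Banach lattice $\Lambda=(\sum L)_S$. It is a projection, since $\sum b_na_n=\mathrm{Id}$. Hence $Y=P(\Lambda)$ has l.u.st. Each row and each column of $P$ is a norm convergent sum of compact operators.

The first column is a compact operator $L\to Y$ whose first coordinate is $a_1b_1=g(K_1)$. It is not approximable, so $Y$ fails the AP.

Since the rows are compact, so are the coordinate maps $y\mapsto y_m$ on $Y$. Thus there are contractions $\Phi_m:L\to\ell_\infty^{k_m}$ with $\|\Phi_my_m\|\ge\|y_m\|-4^{-m}\|y\|$ for all $y\in Y$. The map $y\mapsto(\Phi_my_m)_m$ embeds $Y$ into $(\sum\ell_\infty^{k_m})_S$, and hence into $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sharp}(c)]
By \eqref{E:v} and Proposition \ref{P:comp} with $\cK_n=\{3e_n\}$, we can choose $k_1<k_2<\dots$ such that
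\begin{equation}\label{E:ris}
\|w_1+\dots+w_m\|\le C_1m/f(m),\qquad C_1=15C_0,
\end{equation}
whenever $w_1<\dots<w_m$ are translates of $v_{k_{c_1}},\dots,v_{k_{c_m}}$ with $c_1<\dots<c_m$.

Enumerate the triples $\alpha=(N,j,n)$ with $N\le j<n$ so that $n$ is nondecreasing. Choose successive pairs $a_\alpha<b_\alpha$ of translates of $v_{k_j}$ and $v_{k_n}$, with the corresponding functionals $a_\alpha^*$ and $b_\alpha^*$. Put
$$x_\alpha^*=a_\alpha^*+b_\alpha^*/f(N),\qquad X=S\Big/\bigcap_\alpha\ker x_\alpha^*.$$
The vectors $a_\alpha$ and $f(N)b_\alpha$ have the same image $x_\alpha$ in $X$. Since $X^*$ is spanned by the block sequence $(x_\alpha^*)$, the $x_\alpha$ form a weakly null unconditional basis of $X$.

Suppose that $T:X\to S$ satisfies $\|x\|\le\|Tx\|\le\lambda\|x\|$, and fix $N$. For each $j\ge N$ choose an infinite set $L_j$ and a block sequence $(y_{j,n})_{n\in L_j}$ such that $\sum_{j,n}\|y_{j,n}-Tx_{(N,j,n)}\|\le1$ and $\varphi_j(m)=\lim_{n\in L_j}p_m(y_{j,n})$ exists for all $m$. Below, $n_1<n_2<\dots$ are taken from the appropriate sets $L_j$.

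Lifting $x_\alpha$ to $f(N)b_\alpha$ and using \eqref{E:ris}, we get
$$\sum_{i\le m}p_m(y_{j,n_i})\le f(m^2)\Big\|\sum_{i\le m}y_{j,n_i}\Big\|\le Bm,\qquad B=2C_1\lambda f(N)+2.$$
So $\varphi_j(m)\le B$ for all $j$ and $m$. Lifting $x_\alpha$ to $a_\alpha$, we get for $j_1<\dots<j_N$
\begin{equation}\label{E:diag}
\Big\|\sum_{i\le N}y_{j_i,n_i}\Big\|\le C_1\lambda N/f(N)+1.
\end{equation}
On the other hand $\|\sum_{i\le N}x^*_{(N,j,n_i)}\|\le f(Nk_j)/f(k_j)+1\le3$, so for fixed $j$
\begin{equation}\label{E:row}
\Big\|\sum_{i\le N}y_{j,n_i}\Big\|\ge N/3-1.
\end{equation}

Choose $c$ with $f(k_c)\ge B+1$, and put $M=k_{c+N}$. By compactness there are $j_0<j_1<\dots<j_N$ with $|\varphi_{j_i}(m)-\varphi_{j_0}(m)|<1$ for $m\le M$. Choose $z_1<w_1<\dots<z_N<w_N$, where $w_i$ is a translate of $v_{k_{c+i}}$ and $z_i=y_{j_i,n_i}$ satisfies $p_m(z_i)\ge\varphi_{j_0}(m)-1$ for $m\le M$. Note that $p_m(w_i)\ge1$ for all $m$, and $p_m(w_i)\ge B+1$ for $m\ge M$.

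Now choose inductively integers $M_i$ as in \eqref{E:growth} and terms $u_1<\dots<u_N$ of $(y_{j_0,n})_n$ with $p_m(u_i)\le\varphi_{j_0}(m)+1$ for $m\le M_i$. Then $p_m(u_i)\le3p_m(z_i+w_i)$ for $m\le M_i$. Proposition \ref{P:comp}, together with \eqref{E:ris}, \eqref{E:diag} and \eqref{E:row}, gives
$$\frac N3-1\le15C_0\Big(\frac{C_1(\lambda+1)N}{f(N)}+1\Big).$$
This is false for large $N$, so $X$ does not embed into $S$.
\end{proof}

\end{document}
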